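\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\begin{document}

\newcommand{\Rm}{{\mathbb R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hc}{{\mathcal H}}
\newcommand{\Cc}{{\mathcal C}}
\newcommand{\Kc}{{\mathcal K}}
\newcommand{\Rc}{{\mathcal R}}
\newcommand{\Lc}{{\mathcal L}}
\newcommand{\one}{{\bf 1}}
\newcommand{\Sph}{{\mathbb S}^{d-1}}

\title{Scattering of Bounded Solutions to the Focusing and Defocusing Energy Subcritical Wave Equation without Symmetry, down to the Conformal Power}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
The subject of this paper is the energy subcritical wave equation, with either sign and with real initial data that have no symmetry:
\begin{equation}
\left\{\begin{array}{l} \partial_t^2 u - \Delta u = \mu |u|^p u, \quad (t,x)\in \Rm \times \Rm^d,\\
u(0) = u_0 \in \dot{H}^s (\Rm^d),\\
\partial_t u(0) = u_1 \in \dot{H}^{s-1}(\Rm^d).\end{array}\right.
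\label{eqn}
\end{equation}
The sign $\mu=1$ is focusing, the sign $\mu=-1$ is defocusing, and
\[
 p = \frac{2}{d/2 - s}, \qquad \frac12\le s<1 .
\]
In dimension $3$ this is the range $2\le p<4$. It begins with the cubic equation and ends just below the quintic one. The conserved energy
\[
 E = \int_{\Rm^d} \left(\frac12|\partial_t u|^2 + \frac12|\nabla u|^2 - \frac{\mu}{p+2}|u|^{p+2}\right) dx
\]
need not be finite for such data, and it does not control their norm. We ask whether a solution with maximal lifespan $(T_-,T_+)$ must scatter when
\begin{equation}
 \sup_{0\le t<T_+} \|(u, \partial_t u)\|_{\dot{H}^s\times\dot{H}^{s-1}} < \infty. \label{bound}
\end{equation}

\paragraph{Remark} The norm in (\ref{bound}) is invariant under the scaling $\lambda^{-2/p}u(t/\lambda,x/\lambda)$. At the conformal exponent $s=1/2$ the norm of a free wave is also Lorentz invariant, and below this exponent the critical local theory is not available without symmetry \cite{ls}. The focusing equation has solutions that blow up like those of the ODE, so it needs a hypothesis such as (\ref{bound}). At $s=1$, $d\geq 3$, even (\ref{bound}) is not enough, because there are stationary solutions.

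\paragraph{Earlier work} For radial data in dimension $3$, Shen \cite{shen1} gave a positive answer in the defocusing case with $s>15/16$, and then for both signs with $1/2<s<1$ \cite{shen2}. Dodson and Lawrie \cite{dl} treated the radial cubic equation, and Rodriguez \cite{rod} obtained radial results in dimensions $4$ and $5$. Dodson \cite{d1,d2} removed the hypothesis (\ref{bound}) for the radial defocusing equation in dimension $3$. Killip, Stovall and Visan \cite{ksv} proved, in a range of powers, that (\ref{bound}) fails for solutions of finite energy that blow up in finite time.

The closest result is that of Dodson, Lawrie, Mendelson and Murphy \cite{dlmm}. They proved that (\ref{bound}) implies scattering for general data when $d=3$, $1/2<s<1$ and $\mu=-1$. They left two cases open. The first is the focusing equation: they exclude solutions that travel at the speed of light by a Morawetz estimate, which needs the defocusing sign. The second is the cubic equation, where Lorentz transformations cause a further loss of compactness. We settle both, and the proof is not special to dimension $3$.

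\paragraph{Main theorem} {\it Let $2\le d\le 6$, $1/2\le s<1$ and $\mu=\pm1$. For every $M$ there is a finite $C(M)$ such that a solution of (\ref{eqn}) on an interval $J$ with $\sup_{t\in J}\|(u,\partial_tu)\|_{\dot H^s\times\dot H^{s-1}}\le M$ satisfies
\[
 \|u\|_{L^{p(d+1)/2}(J\times\Rm^d)}\le C(M).
\]
If (\ref{bound}) holds, then $T_+=\infty$ and there is a free wave $\phi_+$ such that
\[
 \lim_{t\to+\infty}\|(u-\phi_+,\partial_tu-\partial_t\phi_+)(t)\|_{\dot H^s\times\dot H^{s-1}}=0 .
\]
For $s=1/2$ the same conclusions hold in every dimension $d\ge2$.}

\medskip
The only restriction that the proof places on $d\geq2$ and $1/2\le s<1$ is
\begin{equation}
 p+2\gamma(1-s)>1,\qquad \gamma=\frac{d-1}{d+1}. \label{cond}
\end{equation}
This holds for $d\le5$ because $p\ge1$, for $d=6$ because $1-s=2(1-p)/p$, and for $s=1/2$ because $p=4/(d-1)$. We do not address the conjecture that (\ref{bound}) is automatic in the defocusing case.

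\paragraph{The structure of the paper} We use the compactness and rigidity method of Kenig and Merle \cite{km1,km2}. Section 2 contains the local theory. After that there are two steps.\\
(I) If the theorem is false, there is a compact family of minimal solutions (Section 3). For $s=1/2$, a sequence of Lorentz transformations can turn the hyperplanes $t=\mathrm{const}$ into null hyperplanes. We therefore allow the equation to be posed along a null foliation.\\
(II) No such family exists (Sections 4 and 5).

The main new point is Proposition 7. In every direction there is a null hyperplane such that a minimal solution has finite space-time norm ahead of it in the future, and behind it in the past. The proof uses only compactness and finite speed of propagation, and it excludes travel at the speed of light for both signs. From this we deduce that the energy is finite, by a form of the double Duhamel argument of \cite{tao,kv,dl,dlmm} that is carried out one direction at a time. The flux through the same hyperplanes shows that the energy-momentum vector is timelike. This bounds the scale and the Lorentz frame, and virial identities as in \cite{km1,dlmm} end the proof.

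\section{Preliminary Results}
We write $z=(t,x)$ and $F(u)=\mu|u|^pu$. Let $\Hc^a$ be the Hilbert space of free waves on $\Rm^{1+d}$ with data in $\dot H^a\times\dot H^{a-1}$. For $a\notin(0,1)$ we only use this as an additional norm on elements of $\Hc^s$. Let $G_+$ and $G_-$ be the retarded and advanced inverses of $\partial_t^2-\Delta$, and let $G=G_+-G_-$. Thus $Gf$ is the free wave
\[
 Gf(t)=\int_{\Rm}\frac{\sin((t-t')\sqrt{-\Delta})}{\sqrt{-\Delta}}f(t')\,dt' .
\]
A measurable set $H\subset\Rm^{1+d}$ is a {\it past set} if it contains the solid backward light cone of each of its points. If $f=0$ on $H$, then $G_+f=0$ on $H$. If $f=0$ outside $H$, then $G_-f=0$ outside $H$. We call these two facts {\it causality}.

\paragraph{Strichartz inequalities} (See \cite{gv,kt}.) Call $(q,r)$ $a$-admissible if
\[
 2<q\le\infty,\qquad r<\infty,\qquad \frac1q+\frac dr=\frac d2-a,\qquad \frac1q\le\gamma a .
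\]
The last condition is the usual one, $2/q+(d-1)/r\le(d-1)/2$. Let $0<a<1$, let $(q,r)$ be $a$-admissible, and let $(\tilde q,\tilde r)$ be $(1-a)$-admissible. Then $v=\phi+G_\pm f$ satisfies
\begin{equation}
 \|v\|_{L^qL^r}+\sup_t\|(v,\partial_tv)\|_{\dot H^a\times\dot H^{a-1}}+\|Gf\|_{\Hc^a}
 \lesssim\|\phi\|_{\Hc^a}+\|f\|_{L^{\tilde q'}L^{\tilde r'}} . \label{str}
\end{equation}
The right side also bounds $\||\nabla|^{a-b-1}\nabla_{t,x}v\|_{L^{q_1}L^{r_1}}$ for any $b$-admissible pair $(q_1,r_1)$.

From now on we fix the $(1-s)$-admissible pair $(\tilde q,\tilde r)$ and the $s$-admissible pair $(q,r)$ given by
\[
 \frac1{\tilde q}=\gamma(1-s),\qquad \frac{p+1}q=1-\frac1{\tilde q}.
\]
Let us check the second pair. The inequality $q>2$ is (\ref{cond}). We have $r<\infty$ because $1/q<2/p$. The inequality $1/q\le\gamma s$ reduces to $p\ge4/(d-1)$, and it is strict if $s>1/2$. The scaling relations give $(p+1)/r=1-1/\tilde r$. Put
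\[
 S=L^qL^r,\quad \tilde S=L^{\tilde q}L^{\tilde r},\quad N=L^{\tilde q'}L^{\tilde r'},\quad \tilde N=L^{q'}L^{r'},\quad Y=L^{q/p}L^{r/p}.
\]
Then (\ref{str}) holds for the triple $(\Hc^s,S,N)$ and for the triple $(\Hc^{1-s},\tilde S,\tilde N)$. By H\"older's inequality,
\[
 \|F(u)\|_N=\|u\|_S^{p+1},\qquad \|Vv\|_N\le\|V\|_Y\|v\|_S,\qquad \|Vv\|_{\tilde N}\le\|V\|_Y\|v\|_{\tilde S}.
\]
We write $\|u\|_{S(W)}=\|\one_Wu\|_S$. If $s=1/2$, then $S=\tilde S=L^{2/\gamma}(\Rm^{1+d})$.

\paragraph{Lemma 1 (Potentials)} {\it (i) If $V\in Y$, then $\sum_{k\ge0}(VG_\pm)^k$ converges in operator norm on $N$ and on $\tilde N$, with a bound that depends only on an upper bound for $\|V\|_Y$.\\
(ii) Suppose that $|V_n|\le V_n'$, where $V_n'$ converges in $Y$, and that $\psi_n\rightharpoonup0$ in $\Hc^{1-s}$. Then $V_n\psi_n\to0$ in $\tilde N$.}

\paragraph{Proof} (i) Cut the $t$-axis into $J$ intervals on each of which $V$ is so small in $Y$ that $VG_\pm$ has norm at most $1/2$ there. Then $VG_\pm$ is a triangular $J\times J$ matrix of bounded operators whose diagonal entries have norm at most $1/2$. Its $k$-th power has norm $O(k^J2^{-k})$.

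(ii) The $\psi_n$ are bounded in $\tilde S$, so we may replace $V_n'$ by a fixed bounded function with compact support. By Rellich's theorem $\psi_n\to0$ in $L^2_{loc}$, and both exponents of $\tilde N$ are at most $2$. \hfill$\square$

\paragraph{Solutions along a foliation} A {\it time function} is $\ell=t$ if $s>1/2$. If $s=1/2$, it is any function $\ell=t-\beta\cdot x$ with $|\beta|\le1$, and we call it {\it null} when $|\beta|=1$. Each set $\{\ell<\tau\}$ is a past set. We write $S(a,b)$ for $S(\{a<\ell<b\})$.

An {\it $\ell$-solution} on $[a,b]\subset[-\infty,\infty]$ consists of $u\in S(a,b)$ and $\Phi:[a,b]\to\Hc^s$ such that
\begin{align*}
 u&=\Phi(a)+G_+(\one_{a<\ell<b}F(u))\quad\hbox{on }\{a<\ell<b\},\\
 \Phi(\tau)&=\Phi(a)+G(\one_{a<\ell<\tau}F(u)).
\end{align*}
The first identity can also be written $u=\Phi(b)+G_-(\one_{a<\ell<b}F(u))$, so the notion is reversible in time. By causality, solutions can be restricted and concatenated. For $\ell=t$ these are the usual strong solutions of (\ref{eqn}), and $\Phi(\tau)$ is the free wave with the same data as $u$ at time $\tau$.

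\paragraph{Theorem 2 (Local theory)} {\it (i) Given $a\in[-\infty,\infty]$ and $\phi\in\Hc^s$, there is a unique maximal $\ell$-solution with $\Phi(a)=\phi$. It exists on $[a,b]$ if $\|\phi\|_{S(a,b)}$ is small. If its $S$ norm is finite up to an end of its lifespan, then that end is infinite and $\Phi$ has a limit there.\\
(ii) There is $\eta>0$ such that if $\|\phi\|_{\Hc^s}\le\eta$, the solution is global, $\|u\|_S\lesssim\|\phi\|_{\Hc^s}$ and $\|\Phi(\tau)\|_{\Hc^s}\le2\|\phi\|_{\Hc^s}$. Consequently every solution satisfies
\begin{equation}
 \|\Phi(\tau)\|_{\Hc^s}\ge\min\{\eta,\|\Phi(a)\|_{\Hc^s}/2\}. \label{lower}
\end{equation}
(iii) Suppose that $\|\tilde u\|_{S(a,b)}\le K$ and
\[
 \|\tilde u-\phi-G_+(\one_{a<\ell<b}F(\tilde u))\|_{S(a,b)}\le\eps\le\eps(K).
\]
Then the solution with $\Phi(a)=\phi$ exists on $[a,b]$, and $\|u-\tilde u\|_{S(a,b)}\le C(K)\eps$.}

\paragraph{Proof} We have $F(u)-F(\tilde u)=V(u-\tilde u)$ with $|V|\lesssim|u|^p+|\tilde u|^p$. Parts (i) and (ii) follow from the contraction principle in $S$, as in \cite{ls}. For (iii), Lemma 1(i) gives $\|u-\tilde u\|_{S(a,\tau)}\le C(K)\eps$ as long as $\|u\|_{S(a,\tau)}\le K+1$. A continuity argument in $\tau$ finishes the proof. \hfill$\square$

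\section{The Compactness Argument}
Let $\Gamma$ be the group of maps $g(z)=z_0+\lambda\Lambda z$ with $\lambda>0$. Here $\Lambda$ is the identity if $s>1/2$, and any Lorentz transformation that preserves the direction of time if $s=1/2$. The action
\[
 (gu)(z)=\lambda^{-2/p}u(g^{-1}z)
\]
preserves the equation and the norms of $\Hc^s$ and $S$. We write $g_n\to\infty$ if $g_n$ leaves every compact subset of $\Gamma$. In that case
\begin{equation}
 \big\||f_1|^\vartheta|g_nf_2|^{1-\vartheta}\big\|_S\to0\qquad(f_1,f_2\in S,\ 0<\vartheta<1). \label{orth}
\end{equation}
It is enough to check this for bounded functions with compact support. If $\lambda_n\to\infty$, then $g_nf_2\to0$ uniformly. The case $\lambda_n\to0$ is symmetric. If $\lambda_n\sim1$, the measure of the intersection of the supports tends to zero. It follows from (\ref{orth}) that $g_n\phi\rightharpoonup0$ for every $\phi\in\Hc^s$.

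\paragraph{Profile decomposition} {\it A bounded sequence in $\Hc^s$ has a subsequence of the form
\[
 \phi_n=\sum_{j\le J}g_n^j\phi^j+r_n^J,\qquad \lim_{J\to\infty}\limsup_{n\to\infty}\|r_n^J\|_S=0,
\]
where $(g_n^j)^{-1}g_n^k\to\infty$ for $j\ne k$, and $(g_n^j)^{-1}r_n^J\rightharpoonup0$ for $j\le J$. Moreover
\[
 \rho:=\lim_J\lim_n\|r_n^J\|_{\Hc^s}^2=\lim_n\|\phi_n\|_{\Hc^s}^2-\sum_j\|\phi^j\|^2_{\Hc^s}.
\]}
This is the general Hilbert space decomposition \cite{tf}, combined with the following fact: if $\phi_n$ is bounded and $g_n\phi_n\rightharpoonup0$ for every sequence $g_n\in\Gamma$, then $\|\phi_n\|_S\to0$. For $s=1/2$ and $d\geq2$ this fact is due to Ramos \cite{ramos}. For $s>1/2$ it follows as in Bahouri and G\'erard \cite{bg}. The refined Sobolev inequality gives $\phi_n\to0$ in $L^\infty L^{2d/(d-2s)}$, and one interpolates with an $s$-admissible pair whose time exponent is slightly smaller than $q$.

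\paragraph{The threshold} Let $M_\ell$ be the supremum of those $M$ for which the $\ell$-solutions with $\sup\|\Phi\|_{\Hc^s}\le M$ have uniformly bounded $S$ norms. It is positive by Theorem 2. By Theorem 2(i) and (\ref{str}), the main theorem follows from $M_t=\infty$. {\it For the rest of the paper we assume that $M_t<\infty$.}

If $s=1/2$, Lorentz invariance shows that $M_\ell=M_t$ for $|\beta|<1$ and $M_\ell=M_{t-x_1}$ for $|\beta|=1$. We fix
\[
 \ell=t-x_1\ \hbox{ if $s=1/2$ and $M_{t-x_1}\le M_t$},\qquad \ell=t\ \hbox{ otherwise},
\]
and put $M_c=M_\ell$. No time function has a threshold smaller than $M_c$.

Let $\Cc$ be the set of $\phi\in\Hc^s$ for which the maximal $\ell$-solution with $\Phi(0)=\phi$ satisfies $\sup\|\Phi\|_{\Hc^s}\le M_c$ and has infinite $S$ norm both on $\{\ell>0\}$ and on $\{\ell<0\}$. These are the {\it minimal solutions}. The set $\Cc$ is invariant under the subgroup $\Gamma_0\subset\Gamma$ that preserves $\{\ell<0\}$.

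\paragraph{Proposition 3} {\it Let $(u_n,\Phi_n)$ be $\ell$-solutions on compact intervals $I_n\ni0$ with $\limsup_n\sup_{I_n}\|\Phi_n\|_{\Hc^s}\le M_c$. Suppose that their $S$ norms on $\{\ell>0\}$ and on $\{\ell<0\}$ both tend to infinity. Then, along a subsequence, $h_n\Phi_n(0)$ converges to an element of $\Cc$ for some $h_n\in\Gamma_0$.}

\paragraph{Proof} We follow the scheme of \cite{km2}. Decompose $\phi_n=\Phi_n(0)$ into profiles, and write
\[
 (g_n^j)^{-1}\{\ell<\tau\}=\{\ell_n^j<\theta_n^j(\tau)\},
\]
where $\ell_n^j$ is a time function and $\theta_n^j$ is affine and increasing. We may assume that $\ell_n^j\to\ell^j$ and $\theta_n^j(0)\to a_j\in[-\infty,\infty]$. Let $(u^j,\Phi^j)$ be the $\ell^j$-solution with $\Phi^j(a_j)=\phi^j$. Call $j$ {\it bad} if this solution has infinite $S$ norm to the future of $a_j$. By Theorem 2(ii) there are finitely many bad indices.

\medskip
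{\it Step 1.} Let $0\le\tau_n\in I_n$ and $\theta_n^j(\tau_n)\to b_j$, and suppose that every $u^j$ exists on $[a_j,b_j]$. We claim that $\|u_n\|_{S(0,\tau_n)}$ is bounded and that
\begin{equation}
 \rho+\sum_j\|\Phi^j(b_j)\|_{\Hc^s}^2\le M_c^2. \label{dec}
\end{equation}
Put $f^j=\one_{a_j<\ell^j<b_j}F(u^j)$ and $U^j=\phi^j+G_+f^j$. The function $U^j$ is defined on all of $\Rm^{1+d}$, and $\sum_j\|U^j\|_S^2<\infty$ by Theorem 2(ii). Define
\[
 \tilde u_n=\sum_{j\le J}g_n^jU^j+r_n^J=\phi_n+\sum_{j\le J}g_n^jG_+f^j .
\]
Expanding the square and using (\ref{orth}), we get $\limsup_n\|\sum_{j\le J} g_n^jU^j\|_S^2\le\sum_j\|U^j\|_S^2$. So $\limsup_n\|\tilde u_n\|_S$ is bounded independently of $J$. By (\ref{orth}) and the inequality
\[
 \Big|F\Big(\sum_{j\le J} y_j\Big)-\sum_{j\le J} F(y_j)\Big|\lesssim_J\sum_{j\ne k}|y_j|^p|y_k|,
\]
we have $\|F(\tilde u_n)-\sum_{j\le J}F(g_n^jU^j)\|_N=o(1)$. Here $o(1)$ refers to the limit $n\to\infty$ followed by $J\to\infty$. The characteristic function of $(g_n^j)^{-1}\{0<\ell<\tau_n\}$ converges almost everywhere to that of $\{a_j<\ell^j<b_j\}$. Hence
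\[
 \|\tilde u_n-\phi_n-G_+(\one_{0<\ell<\tau_n}F(\tilde u_n))\|_S=o(1).
\]
Theorem 2(iii) gives $\|u_n-\tilde u_n\|_{S(0,\tau_n)}=o(1)$, and therefore
\[
 \Phi_n(\tau_n)=\sum_{j\le J}g_n^j\Phi^j(b_j)+r_n^J+o(1)\quad\hbox{in }\Hc^s .
\]
The terms on the right are asymptotically orthogonal. This proves the claim.

\medskip
{\it Step 2.} Fix $K>0$. For each bad $j$ choose $b_j(K)$ with $\|u^j\|_{S(a_j,b_j(K))}=K$. Let $\tau_n^K$ be the least of the numbers $(\theta_n^j)^{-1}(b_j(K))$, or $+\infty$ if no index is bad. Step 1 applies, along a subsequence, to any sequence in $I_n\cap[0,\tau_n^K]$. Since the forward norms of $u_n$ diverge, there is a bad index, and $\tau_n^K\in I_n$ for large $n$. Along a subsequence the least number is attained at one index $j=j(K)$. For this $j$, every value $b_j\in(a_j,b_j(K)]$ can be used in (\ref{dec}).

Suppose that $\rho>0$, or that there are two nonzero profiles. By (\ref{dec}) and (\ref{lower}), $\|\Phi^j\|_{\Hc^s}^2\le M_c^2-\delta$ on $(a_j,b_j(K)]$, where $\delta>0$ does not depend on $K$. For large $K$ this contradicts $M_{\ell^j}\ge M_c$. Hence $(g_n^1)^{-1}\phi_n\to\phi^1$ strongly, the index $1$ is bad, and $\|\Phi^1\|_{\Hc^s}\le M_c$ to the future of $a_1$.

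The same holds to the past of $a_1$. Thus $a_1$ is finite and $M_{\ell^1}\le M_c$. If $\ell$ is null, then so are $\ell_n^1$ and $\ell^1$. If $\ell=t$, then $\ell^1$ is not null, by our choice of $\ell$. In either case there is, along a subsequence, a convergent sequence $k_n\to k$ in $\Gamma$ such that $k_n$ maps $\{\ell_n^1<\theta_n^1(0)\}$ onto $\{\ell<0\}$. Then $h_n=k_n(g_n^1)^{-1}$ lies in $\Gamma_0$, and $h_n\phi_n\to k\phi^1\in\Cc$. \hfill$\square$

\paragraph{Proposition 4 (Minimal solutions)} {\it There is a nonempty compact set $\Kc\subset\Cc$ with $\Cc=\Gamma_0\Kc$. If $(u,\Phi)$ is a minimal solution with lifespan $I=(\tau_-,\tau_+)$, then for $\tau\in I$
\begin{equation}
 \Phi(\tau)=g_\tau\phi_\tau,\qquad \phi_\tau\in\Kc,\qquad g_\tau\in\Gamma,\qquad g_\tau\{\ell<0\}=\{\ell<\tau\}. \label{frames}
\end{equation}
Moreover $\Phi(\tau)\rightharpoonup0$ in $\Hc^s$ as $\tau\to\tau_\pm$.}

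\paragraph{Proof} By the definition of $M_c$ and a translation in time, there is a sequence as in Proposition 3. So $\Cc$ is nonempty. Proposition 3 also shows that every sequence in $\Cc$ has a subsequence that converges in $\Cc$ modulo $\Gamma_0$.

Let $B$ be the unit ball of $\Rm^{1+d}$, and let $\Kc=\{\phi\in\Cc:\|\phi\|_{L^2(B)}\ge c\}$. If $c>0$ is small, then $\Kc$ meets every orbit. Otherwise we would obtain in the limit an element of $\Cc$ all of whose dilates vanish on $B$. The set $\Kc$ is compact, because $g_n\phi\to0$ in $L^2(B)$ when $g_n\to\infty$. A time translate of a minimal solution is minimal, and this gives (\ref{frames}).

If $g_\tau$ converged along a sequence $\tau\to\tau_+$, then $\tau_+$ would be finite and $\Phi(\tau)$ would converge strongly along a subsequence. Theorem 2(i) would then extend the solution. So $g_\tau\to\infty$, and $\Phi(\tau)\rightharpoonup0$. The end $\tau_-$ is treated in the same way. \hfill$\square$

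\section{Regularity of Minimal Solutions}
In this section $(u,\Phi)$ is the minimal solution with $\Phi(0)=\phi\in\Cc$, and $I=(\tau_-,\tau_+)$ is its lifespan. {\it We extend $u$ by zero outside $\{\tau_-<\ell<\tau_+\}$}, and we write $F$ for $F(u)$. Each statement has a time-reversed version, which we use freely.

\subsection{Crossing Null Hyperplanes}
\paragraph{Lemma 5} {\it Let $H$ be a past set, $\tau\in I$ and $W=H\cap\{\ell>\tau\}$.\\
(i) If $u\in S(W)$, then $u=\Phi(\tau)+G_+(\one_WF)$ on $W$.\\
(ii) There is $\eps_0=\eps_0(d,s)>0$ such that if one of the numbers $\|u\|_{S(W)}$ and $\|\Phi(\tau)\|_{S(W)}$ is at most $\eps_0$, then the other is at most twice as large.}

\paragraph{Proof} Let $\tau<b<\tau_+$. By causality, $\Phi(\tau)+G_+(\one_{W\cap\{\ell<b\}}F)$ equals $u$ on $W\cap\{\ell<b\}$ and equals $\Phi(b)$ on $W\cap\{\ell>b\}$. Letting $b\to\tau_+$ and using $\Phi(b)\rightharpoonup0$, we get (i). If $u$ is small on $W$, then (ii) follows from (i) and (\ref{str}). If $\Phi(\tau)$ is small on $W$, we apply a continuity argument to $y(b)=\|u\|_{S(W\cap\{\ell<b\})}$, which satisfies $y\le\|\Phi(\tau)\|_{S(W)}+Cy^{p+1}$. \hfill$\square$

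\paragraph{Definition} Let $H_0=\{\ell<0\}$. A past set $H$ is {\it regular} for $\phi$ if $u$ has finite $S$ norm on the symmetric difference $H\triangle H_0$. In that case we put
\[
 \Phi(H)=\phi+G((\one_H-\one_{H_0})F)\in\Hc^s .
\]
For $\tau\in I$ the set $\{\ell<\tau\}$ is regular, and $\Phi(\{\ell<\tau\})=\Phi(\tau)$. Finite unions and intersections of regular sets are regular, and so is any past set that lies between two regular sets. If $H\subset H'$ are regular, then
\begin{equation}
 u=\Phi(H)+G_+(\one_{H'\setminus H}F)=\Phi(H')+G_-(\one_{H'\setminus H}F)\quad\hbox{on }H'\setminus H. \label{duh}
\end{equation}
Indeed, both expressions equal $\phi+G_+((\one_{H'}-\one_{H_0})F)-G_-((\one_H-\one_{H_0})F)$. On $H'\setminus H$, causality reduces this to $\phi+G_+(\one_{H'\setminus H_0}F)+G_-(\one_{H_0\setminus H}F)$, which is $u$ by Lemma 5(i).

\paragraph{Lemma 6} {\it Let $H$ be regular for $\phi$. Let $\phi_n\to\phi$ in $\Cc$, and let $H^n$ be past sets with $\one_{H^n}\to\one_H$ almost everywhere. Then $H^n$ is regular for $\phi_n$ when $n$ is large, $\one_{H^n\triangle H_0}u_n\to\one_{H\triangle H_0}u$ in $S$, and $\Phi_n(H^n)\to\Phi(H)$ in $\Hc^s$.}

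\paragraph{Proof} Given $\eps\le\eps_0/3$, choose $\tau\in(0,\tau_+)$ with $\|u\|_{S(H\cap\{\ell>\tau\})}\le\eps$. By Theorem 2(iii), $u_n\to u$ in $S(0,\tau)$ and $\Phi_n(\tau)\to\Phi(\tau)$. By Lemma 5(ii) and dominated convergence, $\|\Phi_n(\tau)\|_{S(H^n\cap\{\ell>\tau\})}\le3\eps$ for large $n$. So $u_n$ has norm at most $6\eps$ on the same set. The region $\ell<0$ is treated likewise, and the last assertion follows from (\ref{str}). \hfill$\square$

\medskip
For $\omega\in\Sph$ and $c\in\Rm$ we consider the past set
\[
 H_{\omega,c}=\{t-\omega\cdot x<c\}.
\]
This is the region ahead of a plane that moves in the direction $\omega$ at the speed of light.

\paragraph{Proposition 7} {\it For every $\omega$, the numbers $c$ for which $H_{\omega,c}$ is regular form a nonempty open interval $(c_-,c_+)$. The function $u$ does not vanish identically on $\{c_-<t-\omega\cdot x<c_+\}$.}

\paragraph{Proof} For $\tau\in I$ define
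\[
 A_+(\tau,c)=\|u\|_{S(H_{\omega,c}\cap\{\ell>\tau\})},\qquad A_-(\tau,c)=\|u\|_{S(\{\ell<\tau\}\setminus H_{\omega,c})}.
\]
The function $A_+$ decreases in $\tau$ and increases in $c$, and $A_-$ does the opposite. Whether they are finite does not depend on $\tau$. If $A_+(\tau,c)$ is finite, it tends to zero as $\tau\to\tau_+$.

Let $\eps=\eps_0/3$. The set $\Kc$ is compact in $S$. So there are $R,\delta>0$ such that, for all $\omega'$ and $c'$, every element of $\Kc$ has $S$ norm at most $\eps$ on each of the sets
\[
 \{|t-\omega'\cdot x|\geq R\},\qquad \{c'\le t-\omega'\cdot x\le c'+\delta\}.
\]
There are $\omega(\tau)\in\Sph$, $c(\tau)\in\Rm$ and $w(\tau)>0$ such that the map $g_\tau$ in (\ref{frames}) sends $H_{\omega(\tau),c'}$ onto $H_{\omega,\,c(\tau)+w(\tau)c'}$ for all $c'$. Lemma 5(ii) now gives
\begin{gather}
 A_+(\tau,c(\tau)-Rw(\tau))\le2\eps,\qquad A_-(\tau,c(\tau)+Rw(\tau))\le2\eps, \label{far}\\
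 A_+(\tau,c)\le\eps\quad\Longrightarrow\quad A_+(\tau,c+\delta w(\tau))\le6\eps. \label{widen}
\end{gather}
Therefore $\{c:A_+<\infty\}$ is a nonempty open interval $(-\infty,c_+)$. In the same way $\{c:A_-<\infty\}$ is a nonempty open interval $(c_-,\infty)$.

We must show that $c_-<c_+$, and we may assume that $c_+$ is finite. For any $c<c_+$ the hypothesis of (\ref{widen}) holds when $\tau$ is near $\tau_+$, so that $\delta w(\tau)<c_+-c$. Hence
\[
 w(\tau)\to0\qquad\hbox{as }\tau\to\tau_+ .
\]
The first inequality in (\ref{far}) gives $c(\tau)<c_++Rw(\tau)$. The second one then gives, for $\tau>0$,
\[
 A_-(0,c_++2Rw(\tau))\le A_-(\tau,c(\tau)+Rw(\tau))\le2\eps .
\]
Letting $\tau\to\tau_+$ we obtain $A_-(0,c_+)\le2\eps$. Thus $c_+\in(c_-,\infty)$.

Finally, suppose that $u$ vanishes for $c_-<t-\omega\cdot x<c_+$. Then $u$ has finite norm on $\{\ell>0,\ t-\omega\cdot x<c_+\}$. If $c_+<\infty$, this contradicts $A_+(0,c_+)=\infty$. If $c_+=\infty$, it contradicts $\phi\in\Cc$. \hfill$\square$

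\paragraph{Data on a spacelike hyperplane} Let $\Cc_0$ be the set of $\phi\in\Cc$ for which $\{t<0\}$ is regular, and for such $\phi$ put
\[
 \phi^\flat=\Phi(\{t<0\}).
\]
By Lemma 6, $\Cc_0$ is open in $\Cc$, and $\phi\mapsto\phi^\flat$ is continuous into $\Hc^s$. If $\ell=t$, then $\Cc_0=\Cc$ and $\phi^\flat=\phi$.

If $\ell=t-x_1$, Proposition 7 provides a regular set $H=\{t+x_1<c\}$. The set $\{2t<c+\tau\}$ lies between $H\cap\{\ell<\tau\}$ and $H\cup\{\ell<\tau\}$. Hence
\begin{equation}
 \{2t<c+\tau\}\hbox{ is regular for every }\tau\in I. \label{straight}
\end{equation}
Translations along the null vector $(1,1,0,\dots,0)$ belong to $\Gamma_0$, and by (\ref{straight}) one of them moves $\phi$ into $\Cc_0$. So $\Kc$ is a finite union of compact sets, each of which can be translated into $\Cc_0$. After replacing these sets by their translates, we may assume that $\Kc\subset\Cc_0$.

\subsection{Additional Regularity}
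We use the translation representation of Lax and Phillips \cite{lp}, with the low frequencies suppressed. Fix $\delta>0$. Let $\varphi$ be a smooth radial function on $\Rm^d$ with integral $1$ and support in $|x|<\delta/d$, and let $Q=(1-\varphi*)^d$. For a free wave $\psi$ with Schwartz data define
\[
 \Rc\psi(\omega,\sigma)=\int_{\omega\cdot x=t-\sigma}Q(\partial_t\psi-\omega\cdot\nabla\psi)(t,x)\,dS(x).
\]
This does not depend on $t$, because the Radon transform of $\psi$ solves the wave equation on the line. Let $m=(d-1)/2-s$. By the Fourier slice theorem, $\int_{\Sph}\|\Rc\psi(\omega,\cdot)\|_{H^m(\Rm)}^2d\omega$ is a constant multiple of
\[
 \int_{\Rm^d}(1+|\xi|^2)^m|\xi|^{1-d}|1-\hat\varphi(\xi)|^{2d}\left(|\xi|^2|\hat\psi_0|^2+|\hat\psi_1|^2\right)d\xi ,
\]
where $(\psi_0,\psi_1)$ are the data of $\psi$. Hence $\Rc$ extends to a bounded map from $\Hc^s+\Hc^{1-s}$ into $L^2_\omega H^m_\sigma$, and
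\begin{equation}
 \|\psi\|_{\Hc^{1-s}}\lesssim_\delta\|\Rc\psi\|_{L^2_\omega H^m_\sigma}+\|\psi\|_{\Hc^{s-1}}. \label{radon}
\end{equation}
The value $\Rc Gf(\omega,\sigma)$ is the integral of $Qf$ over the hyperplane $t-\omega\cdot x=\sigma$. By density we obtain, for $f\in N$ and any open set $\Omega\subset\Sph$,
\begin{equation}
 f=0\hbox{ on }\bigcup_{\omega\in\Omega}H_{\omega,c}\quad\Longrightarrow\quad\Rc Gf=0\hbox{ on }\Omega\times(-\infty,c-\delta). \label{supp}
\end{equation}

\paragraph{Lemma 8 (No radiation)} {\it Let $H$ be regular. If $H\supset H_{\omega,c}$ for all $\omega\in\Omega$, then $\Rc\Phi(H)=0$ on $\Omega\times(-\infty,c-\delta)$. If $H\subset H_{\omega,c}$ for all $\omega\in\Omega$, then $\Rc\Phi(H)=0$ on $\Omega\times(c+\delta,\infty)$.}

\paragraph{Proof} For $\tau\in I$ we have
\[
 \Phi(H)=\Phi(\tau)+G(\one_{H\cap\{\ell>\tau\}}F)-G(\one_{\{\ell<\tau\}\setminus H}F).
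\]
By (\ref{supp}) the last term contributes nothing on $\Omega\times(-\infty,c-\delta)$. As $\tau\to\tau_+$, the first term tends to zero weakly and the second tends to zero strongly. The other assertion is the time-reversed one. \hfill$\square$

\paragraph{Proposition 9} {\it The map $\phi\mapsto\phi^\flat$ is locally bounded from $\Cc_0$ into $\Hc^{2-s}$. By interpolation it is continuous into $\Hc^s\cap\Hc^1$.}

\paragraph{Proof} Fix $\phi\in\Cc_0$. By Proposition 7, Lemma 6 and the compactness of the sphere, there are finitely many open caps $\Omega_j$ covering $\Sph$, numbers $c_j$, and $\delta>0$, such that
\[
 H_j^+=\bigcup_{\omega\in\Omega_j}H_{\omega,c_j+3\delta},\qquad H_j^-=\bigcap_{\omega\in\Omega_j}H_{\omega,c_j-3\delta}
\]
are regular. By Lemma 6 they are also regular for all data in a neighborhood of $\phi$ in $\Cc_0$. We use this $\delta$ in the definition of $\Rc$, and put
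\[
 W_j^+=\{t>0\}\cap\bigcup_{\omega\in\Omega_j}H_{\omega,c_j+2\delta},\qquad W_j^-=\{t<0\}\setminus\bigcap_{\omega\in\Omega_j}H_{\omega,c_j-2\delta}.
\]
For $h\in\Rm^d$ with $|h|<\delta$, write $v_h(t,x)=v(t,x+h)$ and $\psi=\phi^\flat_h-\phi^\flat$. Since $0\le2s-1<1$, we have $\psi\in\Hc^{1-s}$. We also have $\|\psi\|_{\Hc^{s-1}}\lesssim|h|$. Define
\[
 f_j^\pm=\one_{W_j^\pm}(F(u_h)-F(u))=V_j^\pm(u_h-u),\qquad |V_j^\pm|\lesssim\one_{W_j^\pm}(|u|^p+|u_h|^p).
\]
The translate of $W_j^+$ by $h$ lies in $\{t>0\}\cap H_j^+$, and similarly for $W_j^-$. Thus $V_j^\pm\in Y$ and $f_j^\pm\in N$. By (\ref{duh}) and causality, $u_h-u=\psi+G_\pm f_j^\pm$ on $W_j^\pm$. Multiplying by $V_j^\pm$ gives $(1-V_j^\pm G_\pm)f_j^\pm=V_j^\pm\psi$. Lemma 1(i) then shows that $f_j^\pm\in\tilde N$ and
\begin{equation}
 \|f_j^\pm\|_{\tilde N}\lesssim\|V_j^\pm\psi\|_{\tilde N},\qquad \|u_h-u\|_{\tilde S(W_j^\pm)}\lesssim\|\psi\|_{\Hc^{1-s}}. \label{lin}
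\end{equation}

Now apply Lemma 8 to
\[
 \Phi(\{t<0\}\cup H_j^+)=\phi^\flat+G(\one_{\{t>0\}\cap H_j^+}F).
\]
Its image under $\Rc$ vanishes on $\Omega_j\times(-\infty,c_j+2\delta)$. Translation by $h$ shifts $\sigma$ by less than $\delta$, so the image of its translate vanishes on $\Omega_j\times(-\infty,c_j+\delta)$. We subtract, and use (\ref{supp}) to discard the sources outside $W_j^+$. Arguing in the same way in the past, we obtain
\begin{align*}
 \Rc\psi&=-\Rc Gf_j^+&&\hbox{on }\Omega_j\times(-\infty,c_j+\delta),\\
 \Rc\psi&=\Rc Gf_j^-&&\hbox{on }\Omega_j\times(c_j-\delta,\infty).
\end{align*}
The two half-lines overlap, and multiplication by a smooth step function is bounded on $H^m(\Rm)$. Hence (\ref{radon}), (\ref{str}) and (\ref{lin}) give
\begin{equation}
 \|\psi\|_{\Hc^{1-s}}\lesssim|h|+\sum_{j,\pm}\|V_j^\pm\psi\|_{\tilde N}. \label{key}
\end{equation}
By Lemma 6 the constant is uniform for data near $\phi$.

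We claim that $\|\psi\|_{\Hc^{1-s}}\lesssim|h|$, uniformly for small $h$ and for data near $\phi$. If not, there are $\phi_n\to\phi$ and $h_n\to0$ for which $\kappa_n=\|\psi_n\|_{\Hc^{1-s}}$ satisfies $\kappa_n/|h_n|\to\infty$. The waves $\psi_n/\kappa_n$ tend to zero in $\Hc^{s-1}$, hence weakly in $\Hc^{1-s}$. By Lemma 6 and the continuity of translations in $S$, the majorants of the potentials $V_{j,n}^\pm$ converge in $Y$. Dividing (\ref{key}) by $\kappa_n$ and using Lemma 1(ii), we get $1\lesssim o(1)$. This proves the claim. The proposition follows by letting $h\to0$ and using Fatou's lemma on the Fourier side. \hfill$\square$

\section{The Exclusion of Minimal Solutions}
Let $\Lc=\frac12(u_t^2-|\nabla u|^2)+\frac\mu{p+2}|u|^{p+2}$. The stress-energy tensor is the symmetric matrix with entries
\[
 \Theta^{00}=u_t^2-\Lc,\qquad \Theta^{0j}=-u_t\partial_ju,\qquad \Theta^{jk}=\partial_ju\,\partial_ku+\delta_{jk}\Lc .
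\]
For a covector $\xi=(1,-\beta)$ we have
\begin{equation}
 \Theta(\xi,\xi)=(u_t+\beta\cdot\nabla u)^2-(1-|\beta|^2)\Lc . \label{quad}
\end{equation}
For $\phi\in\Cc_0$ let $P(\phi)\in\Rm^{1+d}$ be the vector $\int\Theta^{0\alpha}dx$, computed from the data of $\phi^\flat$ at $t=0$. Since $\dot H^s\cap\dot H^1\subset L^{p+2}$, Proposition 9 shows that $P$ is finite and continuous on $\Cc_0$.

\subsection{The Energy-momentum Vector}
\paragraph{Proposition 10} {\it Let $\phi\in\Cc_0$, $\omega\in\Sph$ and $\xi=(1,-\omega)$. If $\theta\in C_c^\infty(c_-,c_+)$ is nonnegative and has integral $1$, then
\begin{equation}
 \xi\cdot P(\phi)=\int_{\Rm^{1+d}}\theta(t-\omega\cdot x)\,(u_t+\omega\cdot\nabla u)^2\,dx\,dt. \label{flux}
\end{equation}
Moreover $P(\phi)$ lies in the open forward light cone.}

\paragraph{Proof} Write $\sigma=t-\omega\cdot x$, and choose $c_1<c_2<c_+$ with $\theta$ supported to the left of $c_1$. Let $W=\{t>0,\ \sigma<c_2\}$. The argument for (\ref{lin}), together with Proposition 9, gives $\|u_h-u\|_{\tilde S(W)}\lesssim|h|$ for small $h$. Thus $\nabla u\in\tilde S(W)$ and $\nabla F\in\tilde N(W)$.

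Let $\zeta$ be smooth, equal to $1$ on $(-\infty,c_1]$ and to $0$ near $[c_2,\infty)$. Put
\[
 f=\one_{t>0}\zeta(\sigma)F,\qquad U=\phi^\flat+G_+f .
\]
By (\ref{duh}), $U=u$ on $\{t>0,\ \sigma<c_1\}$. We have $f\in N$ and $\nabla f\in N+\tilde N$. Apply the Strichartz inequalities to $f$ at frequencies $|\nabla|\lesssim1$, and to $\nabla f$ at frequencies $|\nabla|\gtrsim1$. This shows that $\nabla_{t,x}U\in\tilde S$ and that $(U,U_t)$ is continuous in
\[
 (\dot H^s\cap\dot H^1)\times(\dot H^{s-1}\cap L^2).
\]
It also shows that $U$ approaches the free wave $\phi^\flat+Gf$ in this norm as $t\to+\infty$. In particular $f\,\nabla_{t,x}U\in L^1$, so mollification in $x$ justifies the conservation law $\partial_\alpha\Theta^{\alpha\alpha'}=0$ on $\{t>0,\ \sigma<c_1\}$.

Let $\chi(\sigma)=\int_\sigma^\infty\theta$. We test the conservation law against $\chi(\sigma)\xi$ and use (\ref{quad}):
\[
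 \int_{t=0}\chi\,\Theta^{0\alpha}\xi_\alpha\,dx=\int_{t=T}\chi\,\Theta^{0\alpha}\xi_\alpha\,dx+\int_0^T\!\!\int\theta(\sigma)(u_t+\omega\cdot\nabla u)^2dx\,dt .
\]
The integral at time $T$ tends to zero as $T\to\infty$. To see this, we may replace $U$ by a free wave. By density we may assume that its data have smooth Fourier transforms with compact support disjoint from the line $\Rm\omega$. By non-stationary phase, such a wave decays rapidly in the region $\omega\cdot x\ge t-c_1$.

The same argument applies for $t<0$, with $1-\chi$ in place of $\chi$. Adding the two identities gives (\ref{flux}).

Suppose that $\xi\cdot P(\phi)=0$. Since $\theta$ is arbitrary, $u_t+\omega\cdot\nabla u=0$ for $c_-<\sigma<c_+$. But $u$ has finite $S$ norm on each slab $\{c'<\sigma<c''\}$ with $c_-<c'<c''<c_+$. So $u$ vanishes for $c_-<\sigma<c_+$, contrary to Proposition 7. Thus $(1,-\omega)\cdot P(\phi)>0$ for every $\omega$, which is the last assertion. \hfill$\square$

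\paragraph{Proposition 11} {\it There is a global solution $u$ of (\ref{eqn}) whose energy-momentum vector is $(E,E\beta)$, with $E>0$ and $|\beta|<1$, and there is a function $x(t)$ with $|x(t)|\lesssim1+|t|$, such that
\[
 \{(u,u_t)(t,x(t)+\cdot):t\in\Rm\}
\]
is precompact in $(\dot H^s\cap\dot H^1)\times(\dot H^{s-1}\cap L^2)$.}

\paragraph{Proof} Let $\phi\in\Kc$, and write $g_\tau(z)=z(\tau)+\lambda_\tau\Lambda_\tau z$ in (\ref{frames}). Then $g_\tau^{-1}u$ is the minimal solution with data $\phi_\tau\in\Kc$, and $g_\tau$ maps its regular sets to those of $u$.

The right side of (\ref{flux}) is $\int\theta(\xi\cdot z)\langle\xi,du\rangle^2dz$, where the bracket is the Minkowski product. In this form the identity holds for all positive multiples of $\xi$, provided that $\int\theta=1$ and that $\{\xi\cdot z<c\}$ is regular for $c$ in the support of $\theta$. The change of variables $z=g_\tau(z')$ therefore gives
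\[
 \xi\cdot P(\phi)=\lambda_\tau^{d-2-4/p}\,(\Lambda_\tau^{\mathsf T}\xi)\cdot P(\phi_\tau).
\]
Null covectors span the dual space, so
\[
 P(\phi)=\lambda_\tau^{2s-2}\Lambda_\tau P(\phi_\tau).
\]
By Proposition 10, $P(\Kc)$ is a compact subset of the open forward cone. Taking Minkowski lengths and using $s\ne1$, we find that $\lambda_\tau\sim1$. The Lorentz group acts properly on the open cone, so $\Lambda_\tau$ is bounded too. Hence
\[
 \Phi(\tau)(z(\tau)+\cdot)\in\Kc_1,\qquad \ell(z(\tau))=\tau,
\]
for a compact set $\Kc_1\subset\Cc$. The time of existence is uniform on $\Kc_1$, so $I=\Rm$. Since $\Cc=\Gamma_0\Kc$, every minimal solution has lifespan $\Rm$.

Next we show that
\begin{equation}
 |z(\tau')-z(\tau)|\lesssim1\qquad\hbox{if }|\tau'-\tau|\le1. \label{step}
\end{equation}
By Theorem 2(iii), the waves $\Phi(\tau')(z(\tau)+\cdot)$ range in a compact set that does not contain $0$. They are also translates of elements of $\Kc_1$ by $z(\tau')-z(\tau)$. If these translations were unbounded, a subsequence would tend weakly to zero. This proves (\ref{step}).

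If $\ell=t$, the proposition now follows from Propositions 9 and 10.

Let $\ell=t-x_1$. By (\ref{straight}), all the sets $\{t<t_0\}$ are regular for all minimal solutions. So $\Cc_0=\Cc$, and by (\ref{duh}) $u$ is a global solution of (\ref{eqn}), whose data at time $t_0$ are those of $\Phi(\{t<t_0\})$. By compactness of $\Kc_1$ there are $R,c>0$ such that $u$ has $S$ norm at least $c$ on each ball $|z-z(\tau)|<R$. On the other hand, $u$ has finite norm on $\{t<t_0\}\triangle H_0$ for every $t_0$. Therefore the time coordinate of $z(\tau)$ tends to $\pm\infty$ as $\tau\to\pm\infty$.

By (\ref{step}), for each $t_0$ we can now move some $z(\tau)$ a bounded distance along $(1,1,0,\dots,0)$ to reach a point $(t_0,x(t_0))$. Such translations belong to $\Gamma_0$. Hence $(u,u_t)(t_0,x(t_0)+\cdot)$ are the data of $\psi^\flat$, where $\psi$ ranges in a fixed compact subset of $\Cc$. Proposition 9 gives the precompactness. The proof of (\ref{step}), applied to the flow in $t$, gives $|x(t)|\lesssim1+|t|$. \hfill$\square$

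\subsection{The Virial Identities}
Let $u$ be the solution in Proposition 11. Its local conservation laws are justified as in the proof of Proposition 10. By precompactness,
\begin{equation}
 \lim_{R\to\infty}\sup_t\int_{|x-x(t)|>R}\left(|\nabla_{t,x}u|^2+|u|^{p+2}\right)dx=0. \label{tight}
\end{equation}
Let $\chi\in C_c^\infty(\Rm^d)$ be equal to $1$ on the unit ball. All error terms below are uniform in $t\in[0,T]$ as $T\to\infty$.

\paragraph{The motion of the center} Let $R=CT$, with $C$ so large that $|x(t)|\le R/2$ on $[0,T]$. Put $X(t)=\int x\,\chi(x/R)\,\Theta^{00}dx$. By (\ref{tight}) we have $X'(t)=E\beta+o(1)$ and $X(t)=Ex(t)+o(T)$. Since $E>0$,
\[
 x(t)=\beta t+o(T).
\]

\paragraph{The averaged identities} Now choose instead $R=R(T)$ so that
\[
 R=o(T),\qquad R-\sup_{0\le t\le T}|x(t)-\beta t|\to\infty,
\]
and let $\chi_R=\chi((x-\beta t)/R)$. By the Sobolev embedding, the $L^2$ norm of $u(t)$ on the support of $\chi_R$ is $O(R^s)$. The equation and (\ref{tight}) give
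\begin{align*}
 \frac d{dt}\int\chi_R\,(x_j-\beta_jt)\,\Theta^{0k}\,dx&=\int\Theta^{jk}dx-E\beta_j\beta_k+o(1),\\
 \frac d{dt}\int\chi_R\,u\,u_t\,dx&=\int\left(u_t^2-|\nabla u|^2+\mu|u|^{p+2}\right)dx+o(1).
\end{align*}
Both integrals on the left are $o(T)$. For a density $f$ let $\overline f$ be the limit of $T^{-1}\int_0^T\!\int f\,dx\,dt$, along a sequence $T\to\infty$ for which all the limits below exist. Put $B=\mu\,\overline{|u|^{p+2}}$. We obtain
\[
 \overline\Theta=E\,(1,\beta)\otimes(1,\beta),\qquad \overline{u_t^2-|\nabla u|^2}=-B,\qquad \overline\Lc=-\frac p{2(p+2)}B .
\]

\paragraph{The contradiction} We first average the identity
\[
 \Theta^{00}-\sum_j\Theta^{jj}=u_t^2-|\nabla u|^2-(d+1)\Lc .
\]
This gives
\begin{equation}
 E(1-|\beta|^2)=\frac{(d-1)p-4}{2(p+2)}\,B. \label{trace}
\end{equation}
The left side is positive. If $s=1/2$, then $(d-1)p=4$, and we already have a contradiction. If $s>1/2$, then $(d-1)p>4$, so $B>0$. We now average (\ref{quad}) and use (\ref{trace}):
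\begin{align*}
 \overline{(u_t+\beta\cdot\nabla u)^2}&=(1-|\beta|^2)\left(E(1-|\beta|^2)+\overline\Lc\right)\\
 &=(1-|\beta|^2)\,\frac{(d-2)p-4}{2(p+2)}\,B .
\end{align*}
Since $s<1$, we have $(d-2)p<4$, and the right side is negative. This is impossible. Hence $M_t=\infty$, and the main theorem is proved. \hfill$\square$

\begin{thebibliography}{99}
\bibitem{bg} H. Bahouri and P. G\'erard, High frequency approximation of solutions to critical nonlinear wave equations, Amer. J. Math. 121 (1999).
\bibitem{d1} B. Dodson, Global well-posedness and scattering for the radial, defocusing, cubic nonlinear wave equation, arXiv:1809.08284.
\bibitem{d2} B. Dodson, Global well-posedness for the radial, defocusing, nonlinear wave equation for $3<p<5$, arXiv:1810.02879.
\bibitem{dl} B. Dodson and A. Lawrie, Scattering for the radial 3D cubic wave equation, Anal. PDE 8 (2015).
\bibitem{dlmm} B. Dodson, A. Lawrie, D. Mendelson and J. Murphy, Scattering for defocusing energy subcritical nonlinear wave equations, Anal. PDE 13 (2020); arXiv:1810.03182.
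\bibitem{gv} J. Ginibre and G. Velo, Generalized Strichartz inequalities for the wave equation, J. Funct. Anal. 133 (1995).
\bibitem{kt} M. Keel and T. Tao, Endpoint Strichartz estimates, Amer. J. Math. 120 (1998).
\bibitem{km1} C. E. Kenig and F. Merle, Global well-posedness, scattering and blow-up for the energy-critical focusing non-linear wave equation, Acta Math. 201 (2008).
\bibitem{km2} C. E. Kenig and F. Merle, Scattering for $\dot H^{1/2}$ bounded solutions to the cubic, defocusing NLS in 3 dimensions, Trans. Amer. Math. Soc. 362 (2010).
\bibitem{ksv} R. Killip, B. Stovall and M. Visan, Blowup behaviour for the nonlinear Klein--Gordon equation, Math. Ann. 358 (2014).
\bibitem{kv} R. Killip and M. Visan, The defocusing energy-supercritical nonlinear wave equation in three space dimensions, Trans. Amer. Math. Soc. 363 (2011).
\bibitem{lp} P. D. Lax and R. S. Phillips, Scattering Theory, Academic Press, 1967.
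\bibitem{ls} H. Lindblad and C. D. Sogge, On existence and scattering with minimal regularity for semilinear wave equations, J. Funct. Anal. 130 (1995).
\bibitem{ramos} J. Ramos, A refinement of the Strichartz inequality for the wave equation with applications, Adv. Math. 230 (2012).
\bibitem{rod} C. Rodriguez, Scattering for radial energy-subcritical wave equations in dimensions 4 and 5, arXiv:1602.04540.
\bibitem{shen1} R. Shen, Global well-posedness and scattering of defocusing energy subcritical nonlinear wave equation in dimension 3 with radial data, arXiv:1111.2345.
\bibitem{shen2} R. Shen, On the energy subcritical, nonlinear wave equation in $\Rm^3$ with radial data, Anal. PDE 6 (2013).
\bibitem{tao} T. Tao, A (concentration-)compact attractor for high-dimensional non-linear Schr\"odinger equations, Dyn. Partial Differ. Equ. 4 (2007).
\bibitem{tf} K. Tintarev and K.-H. Fieseler, Concentration Compactness: Functional-Analytic Grounds and Applications, Imperial College Press, 2007.
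\end{thebibliography}

\end{document}
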